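\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\deldel}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title[Semi-positivity without small divisors]
{Semi-positivity of nef divisors of numerical dimension one:
a formal criterion without small divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be an effective nef divisor of numerical dimension one on a compact
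K\"ahler manifold. We prove that $\OO(D)$ carries a smooth metric with
semi-positive curvature if and only if it is unitary flat on every
infinitesimal neighborhood of $D$. No Diophantine condition is imposed, and $D$
may be singular and non-reduced. In particular, Ueda's class $(\gamma)$ does not
occur on compact K\"ahler manifolds. As applications, we obtain an injectivity
theorem for a class of nef line bundles that need not be abundant, and we show
that the blow-up of the plane at any nine points of a smooth cubic has
semi-positive anticanonical bundle. The proof rests on an estimate for the
$\dbar$-equation that is uniform with respect to flat line bundles.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

The injectivity theorems of Koll\'ar \cite{Kol86} and Enoki \cite{Eno90} concern
semi-ample and semi-positive line bundles. Here \emph{semi-positive} means that
there is a smooth hermitian metric with semi-positive curvature. Matsumura
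extended these theorems to metrics with arbitrary singularities.

\begin{theo}[{\cite[Theorem 1.3]{Mat18}}]\label{Mat}
Let $F$ be a line bundle on a compact K\"ahler manifold $X$, let $h$ be a
singular metric on $F$ with semi-positive curvature current, and let
$\sigma\neq0$ be a section of $F^m$, $m>0$, with $|\sigma|_{h^m}$ bounded. Then
\[
H^q(X,K_X\otimes F\otimes\II(h))\xrightarrow{\ \otimes\sigma\ }
H^q(X,K_X\otimes F^{m+1}\otimes\II(h^{m+1}))
\]
is injective for every $q$.
\end{theo}

The natural choice of $h$ is a metric $h_{\min}$ with minimal singularities. To
know what the theorem says about a given nef line bundle, one therefore has to
understand $h_{\min}$, which is a transcendental object. For nef and abundant
line bundles its multiplier ideals are trivial (see
\cite[Corollary 4.1]{Mat18}). Without abundance, it is hard even to decide
whether $h_{\min}$ is bounded. The difficulty already appears for $F=\OO_X(D)$,
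where $D$ is an effective nef divisor of numerical dimension one
\cite[Example 1.7]{DPS94}. In this paper we give a necessary and sufficient
condition for semi-positivity in this case.

We call a line bundle on a complex space \emph{flat} if it can be defined by
locally constant transition functions with values in $U(1)$. For $\ell\ge1$, we
write $\ell D$ also for the complex subspace defined by $\OO_X(-\ell D)$.
Suppose for a moment that $D$ is smooth with flat normal bundle $N$. If
$\OO_X(D)$ is flat on $\ell D$, the obstruction to flatness on $(\ell+1)D$ is
Ueda's class in $H^1(D,N^{-\ell})$. When all these classes vanish, $D$ is said
to be of \emph{infinite type}, and one obtains a formal flat structure. Its
coefficients are found by inverting $\dbar$ on $N^{-\ell}$. This costs a factor
$1/d(N^{\ell},\mathbf 1)$, where $d$ is an invariant distance on the group of
flat line bundles. Convergence is thus a problem of small divisors.

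\begin{theo}[\cite{Ued83}, cf.\ \cite{Arn76}]\label{Ueda}
Let $D$ be a smooth compact curve of infinite type in a complex surface. If $N$
is torsion, or if $-\log d(N^\ell,\mathbf 1)=O(\log \ell)$, then $\OO(D)$ is
flat on a neighborhood of $D$.
\end{theo}

Ueda also constructed, from non-linearizable germs of one variable, curves of
infinite type for which the conclusion fails. They form his class $(\gamma)$.
To our knowledge it has remained open whether this class occurs in projective or
compact K\"ahler manifolds; see \cite{Nee89} and \cite{CLPT18} for this circle
of problems. The best known test case is the blow-up of $\mathbb P^2$ at nine
points of a smooth cubic. The question whether its anticanonical bundle is
semi-positive goes back to \cite{DPS96}, and Brunella \cite{Bru10} answered it
under the Diophantine condition of Theorem \ref{Ueda}. Koike
\cite{Koi17,Koi19} treated singular curves, again with a Diophantine condition
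in the non-torsion flat case.

Our main result shows that on a compact K\"ahler manifold no arithmetic
condition is needed, in any dimension and for any singularities of $D$.

\begin{theo}[The Main Result]\label{main}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge2$,
and let $D\ne0$ be an effective divisor with $c_1(D)^2\cdot\omega^{n-2}=0$.
Then the following conditions are equivalent.
\begin{itemize}
\item[(A)] $\OO_X(D)$ is semi-positive.
\item[(B)] $\OO_X(D)$ is flat on a neighborhood of the support of $D$.
\item[(C)] $\OO_X(D)|_{\ell D}$ is flat for every $\ell\ge1$.
\end{itemize}
\end{theo}

\begin{cor}\label{nine}
Let $X$ be the blow-up of $\mathbb P^2$ at any nine points of a smooth cubic.
Then $K_X^{-1}$ is semi-positive. In particular, $X$ carries a K\"ahler metric
with non-negative Ricci curvature. The complement of the strict transform of the
cubic is never Stein.
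\end{cor}

\begin{rem}
(1) The new implication is (C)$\Rightarrow$(B). The implication
(B)$\Rightarrow$(A) is standard (see \cite{Bru10}), and (A)$\Rightarrow$(B) is
due to Koike \cite{Koi21} for smooth $D$. We include short proofs of both.

(2) By Ueda's examples, (C)$\Rightarrow$(B) is false for germs of neighborhoods.
It follows that those examples cannot be embedded in a compact K\"ahler surface.

(3) The theorem concerns the line bundle $\OO_X(D)$ only. It does not assert
that a neighborhood of $D$ is isomorphic to a neighborhood in the normal bundle,
nor a formal principle for other line bundles. For the failure of such stronger
statements, compare \cite{FT26} and \cite{Koi26}.
\end{rem}

Further applications are given in Section \ref{S4}. They include an injectivity
theorem without multiplier ideals (Corollary \ref{inj}), the determination of
$h_{\min}$ for smooth curves of square zero (Corollary \ref{curve}), and the
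linearization of holonomy groups of compact leaves (Corollary \ref{hol}).

Let us explain the proof of (C)$\Rightarrow$(B). In Step \ref{St1}, an argument
from Hodge theory in the spirit of Neeman \cite{Nee89} settles the case where a
power of $N$ extends to a flat line bundle on $X$. In the remaining case we move
$D$ in a formal family of divisors, as Kodaira and Spencer \cite{KS59} do, except
that the parameter takes values in $N$. Step \ref{St2} gives an explicit
recursion for this family, and Step \ref{St3} shows that (C) kills its
obstructions. At the $m$-th stage one has to solve on $D$ an equation
$\dbar v=\psi_m$ with values in $N^{-m}$. The main point is that $\psi_m$ is not
an arbitrary form on $D$. It is the restriction of a $\dbar$-closed form with
\emph{compact support} in a fixed neighborhood of $D$. For such forms we prove an
estimate whose constant does not depend on the flat line bundle
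(Theorem \ref{key}). Convergence then follows from a majorant series in
Step \ref{St4}.

Section \ref{S2} contains preliminary facts, Section \ref{S3} the proof of the
main result, and Section \ref{S4} the applications. The uniform estimate is
proved in Section \ref{S5}. There we pass between $\dbar$-equations and \v Cech
cochains by means of Montel's theorem and the open mapping theorem, following the
method of \cite[Section 5]{Mat18}.

\section{Preliminaries}\label{S2}

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of dimension
$n\ge2$, and $D=\sum d_iD_i\neq0$ is an effective divisor with support $|D|$. We
put $L:=\OO_X(D)$ and $\II:=\OO_X(-D)$, and we denote by $s$ the canonical
section of $L$. For divisors $A$ and $B$ we put
$A\cdot B:=c_1(A)\,c_1(B)\,\omega^{n-2}$. The words ``near $D$'' mean ``on some
neighborhood of $|D|$''.

\subsection{Flat line bundles}

A line bundle on a manifold is flat if and only if it has a smooth metric with
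zero curvature. Hence $L$ is flat near $D$ as soon as $L^k$ is flat near $D$ for
some $k\neq0$.

\begin{lemm}\label{max}
Assume that $|D|$ is connected. Let $g$ be a section over $|D|$ of a flat line
bundle. Suppose that, in flat frames, $g$ is locally the restriction of a
complex-valued pluriharmonic function. Then $g$ is locally constant in flat
frames. Consequently:
\begin{itemize}
\item[(1)] A $U(1)$-local system on $|D|$ is determined by the holomorphic line
bundle it defines on $D_{\rm red}$.
\item[(2)] The natural map $H^1(|D|,\sqrt{-1}\R)\to H^1(D,\OO_D)$ is injective.
\end{itemize}
\end{lemm}

\begin{proof}
The function $|g|^2$ is plurisubharmonic on $|D|$, hence constant. On the regular
locus, $0=\partial\dbar|g|^2=\partial g\wedge\overline{\partial g}
+\overline{\dbar g}\wedge\dbar g$, so $dg=0$. This proves the first assertion,
and (1) follows. For (2), suppose that a cocycle of imaginary constants is the
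coboundary of holomorphic functions $g_j$ on $D$. Then the functions
${\rm Re}\,g_j$ glue, so they are constant. Thus the $g_j$ are locally constant
on $|D|$, and the cocycle is the coboundary of $\sqrt{-1}\,{\rm Im}\,g_j$.
\end{proof}

\subsection{Divisors of fiber type}

\begin{defi}
We say that $D$ is \emph{of fiber type} if $|D|$ is connected, the $d_i$ have no
common factor, and $D\cdot D_i=0$ for every $i$.
\end{defi}

\begin{lemm}\label{fiber}
Let $D$ be of fiber type, and let $E$ be a flat line bundle near $D$.
\begin{itemize}
\item[(1)] An integral divisor $A$ supported on $|D|$ with $A\cdot A\ge0$ is an
integral multiple of $D$.
\item[(2)] $H^0(D,\OO_D)=\C$, and $H^0(D,E)=0$ if the local system $E$ is
non-trivial on $|D|$.
\item[(3)] If $E$ has a non-zero holomorphic section on a connected neighborhood
of $|D|$ that vanishes on $|D|$, then $L$ is flat near $D$.
\end{itemize}
\end{lemm}

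\begin{proof}
(1) This is Zariski's lemma. Writing $A=\sum x_id_iD_i$, we have
\[
A\cdot A=-\sum_{i<j}(x_i-x_j)^2d_id_j\,D_i\cdot D_j,
\]
and $D_i\cdot D_j>0$ whenever $D_i\ne D_j$ meet. So all $x_i$ are equal, and
their common value is an integer.

(2) Let $0\neq g\in H^0(D,E)$, and let $A$ be the largest divisor with
$0\le A\le D$ on which $g$ vanishes. Then $A\neq D$. On each component $D_i$ of
$D-A$, the section $g$ induces a non-zero section of $E\otimes\OO(-A)$, so
$A\cdot D_i\le0$. Hence $A\cdot A=-A\cdot(D-A)\ge0$, and $A=0$ by (1). Thus
$H^0(D,E)$ injects into $H^0(D_{\rm red},E)$, and Lemma \ref{max} applies.

(3) Write the divisor of the section as $A+R$, where $A>0$ is supported on $|D|$
and $R$ contains no $D_i$. The section induces a non-zero section of
$E\otimes\OO(-A)$ on each $D_i$. Hence $A\cdot D_i\le0$, with strict inequality
if $R$ meets $D_i$. Since $\sum d_iA\cdot D_i=A\cdot D=0$, all these numbers
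vanish. Therefore $R$ is disjoint from $|D|$, and $A=kD$ with $k>0$ by (1). Thus
$L^k\cong E$ near $D$.
\end{proof}

The next lemma is a version for singular divisors of an argument in
\cite{Nee89}.

\begin{lemm}\label{hodge}
Let $D$ be of fiber type, and let $Q$ be a flat line bundle on $X$. If
$H^1(X,Q)\to H^1(D,Q)$ is not injective, then $L$ is flat near $D$.
\end{lemm}

\begin{proof}
By Hodge theory, a non-zero class in the kernel is represented by
$\overline\alpha$, where $\alpha\neq0$ is a closed holomorphic $1$-form with
values in $Q^{-1}$. Write $\alpha=df_j$ locally. The $\overline{f_j}$ are local
$\dbar$-primitives of $\overline\alpha$. Hence there are holomorphic $g_j$ such
that the $\overline{f_j}+g_j$ glue along $|D|$. By Lemma \ref{max} they are
locally constant on $|D|$. So $f_j$ is both holomorphic and anti-holomorphic on
$|D|$, and is therefore locally constant there.

At each point of $|D|$, the form $\alpha$ thus has a unique germ of primitive
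vanishing on $|D|$. These germs glue to a non-zero section of $Q^{-1}$ near $D$,
and Lemma \ref{fiber} (3) applies.
\end{proof}

\subsection{Semi-positivity and flatness}

\begin{prop}\label{AB}
If $L$ is flat near $D$, then $L$ is semi-positive. The converse holds when
$D\cdot D=0$.
\end{prop}

\begin{proof}
Let $h_0$ be a flat metric on a neighborhood of $|D|$, and put
$\tau:=\log|s|^2_{h_0}$. After shrinking the neighborhood, $\{\tau\le t\}$ is
compact for some $t$. Choose a smooth concave function $\chi$ with $\chi(x)=x$
for $x\le t-2$ that is constant for $x\ge t-1$. The formula
$\log|s|_h^2=\chi(\tau)$, extended by a constant, defines a smooth metric $h$ on
$L$. Its curvature is
$-\chi''(\tau)\sqrt{-1}\partial\tau\wedge\dbar\tau\ge0$.

Conversely, let $h$ be a smooth metric with curvature $\Theta\ge0$, and put
$u:=-\log|s|_h^2$. Then $\Theta=\deldel u$ outside $|D|$. Since $D\cdot D=0$, we
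have $\Theta^2\wedge\omega^{n-2}\equiv0$. Choose $0\le\eta\in C_c^\infty(\R)$ such
that $S:=\eta(u)\sqrt{-1}\partial u\wedge\dbar u$ is not identically zero. Choose
$\chi$ with $\chi''=\eta$ and $\chi=0$ near $+\infty$. Then $\chi(u)$ is smooth on
$X$, and $\deldel\chi(u)=S+\chi'(u)\Theta$. Stokes' theorem gives
\[
\int_XS\wedge\Theta\wedge\omega^{n-2}=0.
\]
Since $\Theta\geq0$, it follows that $\Theta$ is proportional to $S$ at every
point where $S\neq0$. Hence $dS=\pm\eta(u)\,du\wedge\Theta=0$.

The classes of $S$ and $\Theta$ are non-zero, isotropic and orthogonal for the
intersection form defined by $\omega^{n-2}$. By the Hodge index theorem they are
proportional. By the $\partial\dbar$-lemma, $L$ has a smooth metric whose
curvature is a multiple of $S$, and $S$ vanishes near $D$.
\end{proof}

\section{Proof of the main result}\label{S3}

The implication (B)$\Rightarrow$(C) is trivial. By Proposition \ref{AB}, it
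remains to prove the following.

\begin{theo}\label{CB}
If $L|_{\ell D}$ is flat for every $\ell\ge1$, then $L$ is flat near $D$.
\end{theo}

We use the following estimate, which is proved in Section \ref{S5}. We fix a
smooth metric on $L$ and give flat line bundles their flat metrics. The symbol
$\|\bullet\|$ denotes the supremum norm.

\begin{theo}[The key estimate]\label{key}
Let $D$ be of fiber type with $H^1(X,L^{-1})=0$, and let $U$ be an open
neighborhood that deformation retracts onto $|D|$. Then there are a compact
neighborhood $K\subset U$ of $|D|$ and a constant $C$ with the following
property.

Let $E$ be a flat line bundle on $U$ that is not the restriction of a flat line
bundle on $X$. Let $\psi$ be a smooth $\dbar$-closed $E$-valued $(0,1)$-form,
supported in $K$, whose class restricts to zero in $H^1(D,E)$. Then there are a
smooth section $v$ of $E$ and a smooth $L^{-1}\otimes E$-valued $(0,1)$-form
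$\theta$, both supported in $K$, such that
\[
\dbar v=\psi+s\theta\qquad\text{and}\qquad\|v\|+\|\theta\|\le C\|\psi\|.
\]
\end{theo}

The equation says that $v$ is a primitive of $\psi$ on the complex space $D$.
What matters is that $C$ is independent of $E$.

\begin{proof}[Proof of Theorem \ref{CB}]
The proof has four steps.

\begin{step}[Reductions and the resonant case]\label{St1}
We may treat each connected component of $|D|$ separately, so we assume that
$|D|$ is connected. Since $L|_D$ is flat, we have $D\cdot D_i=0$ for all $i$.

Suppose that $D=kD_0$. On $\ell D$, choose local frames of $\OO(D_0)$ whose $k$-th
powers are flat unitary frames of $L$. The $k$-th powers of their transition
functions are locally constant of modulus one, so the same holds for the
transition functions themselves. Thus $D_0$ also satisfies the hypothesis, and we
may assume that $D$ is of fiber type.

Fix a neighborhood $U$ that deformation retracts onto $|D|$. By
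Lemma \ref{max} (1), there is a single flat line bundle $N$ on $U$ such that
$L\otimes N^{-1}$ is trivial on $\ell D$ for every $\ell$. Fix a trivialization
on $D$. Since $H^0(D,\OO_D)=\C$, it extends to $\ell D$ for every $\ell$.

By a \emph{system of order $\ell$} we mean a family of local holomorphic frames
$e$ of $L\otimes N^{-1}$, defined near the points of $|D|$, that represent such an
extension. Then $w:=s/e$ is a local holomorphic section of $N$ with divisor $D$.
For two members $e,e'$ of the system we have
\begin{equation}\label{diff}
w^{-k}-w'^{-k}\in\II^{\ell-k}\otimes N^{-k}\qquad(1\le k\le\ell).
\end{equation}

Suppose that $N^{-m}=Q|_U$ for some $m\geq1$ and some flat line bundle $Q$ on
$X$. Take a system of order $m+1$. By \eqref{diff}, the principal parts $w^{-m}$
define a class in $H^1(X,Q)$ that restricts to zero on $D$. If this class is
non-zero, we conclude by Lemma \ref{hodge}. If it is zero, then $Q$ has a
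meromorphic section on $X$ that differs locally from $w^{-m}$ by a holomorphic
section. Near $D$ its divisor is $-mD$, so $L$ is flat near $D$.

We may therefore assume that
\begin{equation}\label{nonres}
\text{no $N^{-m}$ with $m\ge1$ is the restriction of a flat line bundle on $X$.}
\end{equation}
In particular $H^0(D,N^{-m})=0$ for $m\ge1$, by Lemma \ref{fiber} (2). By
Lemma \ref{hodge}, we may also assume that $H^1(X,\OO_X)\to H^1(D,\OO_D)$ is
injective. Together with $H^0(D,\OO_D)=\C$, this gives $H^1(X,L^{-1})=0$. Hence
Theorem \ref{key} applies to all the bundles $N^{-m}$, with the same $K$ and $C$.
\end{step}

\begin{step}[A formal family of divisors]\label{St2}
Patch the frames $-e$ of a system of order one by smooth cut-off functions that
are supported in $K$ and have sum $1$ near $D$. We obtain a smooth section $\phi$
of $L\otimes N^{-1}$, supported in $K$, such that
\begin{equation}\label{phi}
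\phi\equiv-e\mod s\,C^\infty
\end{equation}
near $D$. This congruence holds for the frames of every system. It shows that
$\dbar\phi=s\psi_1$, where $\psi_1$ is a smooth $N^{-1}$-valued $(0,1)$-form
supported in $K$.

Let $c$ be a formal variable with values in $N$. We shall construct series
\[
\psi=\sum_{m\ge1}\psi_mc^m,\qquad v=\sum_{m\ge1}v_mc^m,\qquad
\theta=\sum_{m\ge1}\theta_mc^m
\]
whose coefficients are smooth and supported in $K$. Here $v_m$ is a section of
$N^{-m}$, and $\psi_m$ and $\theta_m$ are $(0,1)$-forms with values in $N^{-m}$ and
$L^{-1}\otimes N^{-m}$. They are to satisfy
\begin{gather}
\psi=c\,\exp(v)\,(\psi_1+\phi\,\theta),\label{rec1}\\
\dbar v_m=\psi_m+s\theta_m,\qquad
\|v_m\|+\|\theta_m\|\le C\|\psi_m\|.\label{rec2}
\end{gather}

Suppose that $v_k$ and $\theta_k$ have been constructed for $k<m$. Then
\eqref{rec1} defines $\psi_1,\dots,\psi_m$. Put
\[
s_c:=s+c\,\phi\exp(v).
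\]
Modulo $c^{m+1}$ we have
\begin{equation}\label{holo}
\dbar s_c=c\exp(v)\big(s\psi_1+\phi\psi+s\phi\theta\big)
=s\psi+c\,\phi\exp(v)\,\psi=\psi\,s_c .
\end{equation}
Outside $|D|$, write $\log(s_c/s)=\sum_{k\ge1}\lambda_kc^k$. The coefficients
$\lambda_1,\dots,\lambda_m$ are already defined, and \eqref{holo} gives
\begin{equation}\label{lam}
\dbar\lambda_k=\psi_k\qquad(k\le m).
\end{equation}
In particular $\psi_m$ is $\dbar$-closed. We show in the next step that its class
vanishes in $H^1(D,N^{-m})$. Theorem \ref{key} then provides $v_m$ and $\theta_m$
satisfying \eqref{rec2}, and the recursion continues.
\end{step}

\begin{step}[Vanishing of the obstructions]\label{St3}
Take a system of order $m+1$. For each of its frames $e$ and each $k\le m$, put
\[
u_k:=\lambda_k+\frac1k\,w^{-k}.
\]
By \eqref{diff}, a change of frame within the system changes $u_k$ by a
holomorphic section of $\II\otimes N^{-k}$.

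\begin{claim}
The sections $u_1,\dots,u_m$ extend smoothly across $|D|$.
\end{claim}

We have $u_1=(\phi+e)/s$, which is smooth by \eqref{phi}. Assume that
$u_1,\dots,u_k$ are smooth, where $k<m$. We first show that
\begin{equation}\label{cong}
v_j\equiv u_j\mod s\,C^\infty\qquad(j\le k).
\end{equation}
The form $\theta_j$ is $\dbar$-closed by \eqref{rec2}, so locally
$\theta_j=\dbar y$ with $y$ smooth. By \eqref{rec2} and \eqref{lam}, the section
$v_j-sy-u_j$ is holomorphic. Its class modulo $\II$ depends neither on $y$ nor on
the frame $e$. It therefore defines an element of $H^0(D,N^{-j})=0$. This proves
\eqref{cong}.

Now consider the local series with smooth coefficients
\[
\widetilde s_c:=(s-ce)\exp\Big(\sum_{j\le k}u_jc^j\Big).
\]
Since $\log(1-c/w)=-\sum_{j\ge1} w^{-j}c^j/j$, we have
\[
\log(s_c/s)-\log(\widetilde s_c/s)\equiv u_{k+1}c^{k+1}\mod c^{k+2}.
\]
So the coefficient of $c^{k+1}$ in $s_c-\widetilde s_c$ equals $s\,u_{k+1}$. On the
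other hand, by \eqref{phi} and \eqref{cong}, the coefficients of $c^{k+1}$ in $s_c$
and $\widetilde s_c$ are congruent modulo $s\,C^\infty$. Indeed, both are congruent
to the coefficient of $c^k$ in $-e\exp(\sum_{j\le k}u_jc^j)$. Hence $u_{k+1}$ is
smooth, and the claim follows.

Thus the $u_m$ are smooth local primitives of $\psi_m$ whose differences lie in
$\II\otimes N^{-m}$. This means that the class of $\psi_m$ vanishes in
$H^1(D,N^{-m})$.
\end{step}

\begin{step}[Convergence]\label{St4}
Put $M:=\max\{1,C,\|\phi\|,\|\psi_1\|\}$ and $P(t):=\sum_{m\ge1}\|\psi_m\|t^m$. By
\eqref{rec1} and \eqref{rec2}, each coefficient of $P$ is at most the
corresponding coefficient of
\[
Mt\,\exp(MP)\,(1+MP).
\]
The coefficient of $t^m$ in this series involves only $\|\psi_k\|$ with $k<m$. By
the implicit function theorem, the equation $G=Mt\exp(MG)(1+MG)$ has a convergent
solution with $G(0)=0$. By induction on $m$, the series $G$ majorizes $P$. Hence,
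for some $r>0$, the series $\psi$, $v$ and $s_c$ converge uniformly on the disc
bundle $\{|c|<r\}\subset N$.

Let $V$ be a small coordinate ball centered at a point of $|D|$, and trivialize
$N$ on a larger ball by a flat frame. Solve $\dbar p_m=\psi_m$ on $V$ with
$\sup_V|p_m|\le C'\|\psi_m\|$, where $C'$ is independent of $m$. By \eqref{holo},
the series
\[
T(x,c):=\exp\Big(-\sum_{m\ge1}p_m(x)c^m\Big)\,s_c(x)
\]
has holomorphic coefficients. It converges uniformly, so $T$ is holomorphic in
$(x,c)$. Moreover $T(x,0)=s(x)$, and $\partial_cT(x,0)=\phi(x)-p_1(x)s(x)$ does not
vanish on $|D|$.

By the implicit function theorem, near each point of $|D|$ in the zero section,
the set $\{s_c=0\}$ is the graph $c=W(x)$ of a holomorphic section of $N$ with
divisor $D$. The set $\{s_c=0\}$ is globally defined, so these germs glue. Thus
$N$ has a holomorphic section $W$ near $D$ with divisor $D$. Therefore
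$L\cong N$ near $D$. \qedhere
\end{step}
\end{proof}

\section{Applications}\label{S4}

We first return to the injectivity theorem.

\begin{cor}\label{inj}
Assume that $L|_{\ell D}$ is flat for every $\ell\geq1$. This holds, for instance,
if $L|_D$ is flat and $H^1(D,L^{-\ell})=0$ for all $\ell\ge1$. Let $F$ be a line
bundle whose real Chern class is a positive multiple of $c_1(L)$. Then $F$ is
semi-positive, and for every non-zero section $\sigma$ of $F^m$, $m>0$, the map
\[
H^q(X,K_X\otimes F)\xrightarrow{\ \otimes\sigma\ }H^q(X,K_X\otimes F^{m+1})
\]
is injective for every $q$.
\end{cor}

\begin{proof}
Suppose that $L|_D=N|_D$, with $N$ flat near $D$. The obstruction to extending a
trivialization of $L\otimes N^{-1}$ from $\ell D$ to $(\ell+1)D$ lies in
$H^1(D,L^{-\ell})$. This justifies the second sentence. By Theorem \ref{main} and
the $\partial\dbar$-lemma, $F$ has a smooth metric with semi-positive curvature.
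Apply Theorem \ref{Mat} to this metric.
\end{proof}

For example, the corollary applies whenever $D$ is a complex torus whose normal
bundle is flat and not torsion. In that case $L$ has Kodaira dimension zero, so it
is not abundant.

For smooth curves, Theorem \ref{main} supplies the case that was missing in the
description of $h_{\min}$.

\begin{cor}\label{curve}
Let $D$ be a smooth connected curve with $D^2=0$ on a compact K\"ahler surface
$X$, and let $h_{\min}$ be a metric with minimal singularities on $L$. Exactly one
of the following holds.
\begin{itemize}
\item[(1)] $D$ is of infinite type. Then $L$ is semi-positive,
$\II(h_{\min}^m)=\OO_X$ for all $m>0$, and $X\setminus D$ is not Stein.
\item[(2)] $D$ is of finite type. Then $\II(h_{\min}^m)=\OO_X(-mD)$ for all $m>0$,
and $X\setminus D$ is strongly pseudoconvex.
\end{itemize}
\end{cor}

\begin{proof}
For a curve of finite type, Koike \cite{Koi15} showed that $|s|^{-2}$ has minimal
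singularities, and Ueda \cite[Theorem 1]{Ued83} constructed a strictly
plurisubharmonic function near $D$ that tends to infinity along $D$. This gives
(2). In case (1), Theorem \ref{main} gives semi-positivity and a flat metric $h_0$
near $D$. For small $t>0$, the set $\{|s|_{h_0}=t\}$ is compact and is a union of
complex curves. No strictly plurisubharmonic function can attain its maximum on
such a set, so $X\setminus D$ is not Stein.
\end{proof}

The next theorem contains Corollary \ref{nine}. It uses Theorem \ref{main} for
singular divisors as well.

\begin{theo}\label{anti}
Let $X$ be a smooth projective rational surface with $K_X^{-1}$ nef and
$K_X^2=0$, and let $D\in|-K_X|$. Then $K_X^{-1}$ is semi-positive if and only if
$\OO_D(D)$ is flat. In particular:
\begin{itemize}
\item[(1)] If $D$ is smooth, then $K_X^{-1}$ is semi-positive.
\item[(2)] If $D$ is a nodal rational curve or a cycle of rational curves, then
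$K_X^{-1}$ is semi-positive if and only if
$\OO_D(D)\in{\rm Pic}^0(D)\cong\C^*$ has modulus one.
\item[(3)] If $|D|$ is simply connected, then $K_X^{-1}$ is semi-positive if and
only if $\OO_D(D)$ is trivial.
\end{itemize}
\end{theo}

\begin{proof}
Necessity follows from Theorem \ref{main}. Conversely, assume that
$\OO_D(D)=N|_D$ with $N$ flat near $D$. Since $H^1(X,K_X)=0$, the support $|D|$ is
connected. Since $X$ contains a $(-1)$-curve, the class $K_X$ is not divisible.
Hence $D$ is of fiber type. The dualizing sheaf of $D$ is trivial, so
\[
H^1(D,N^{-\ell})\cong H^0(D,N^\ell)^*.
\]
By Lemma \ref{fiber} (2), this space vanishes unless $N^\ell$ is trivial.

If $N$ is not torsion, Corollary \ref{inj} applies. If $N$ has order $m$, the
obstructions with $\ell<m$ vanish, so there is a system of order $m$. By
\eqref{diff}, the differences of the functions $w^{-m}$ are holomorphic. Since
$H^1(X,\OO_X)=0$, there is a meromorphic function on $X$ with these principal
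parts. Thus $L$ is flat near $D$, and Proposition \ref{AB} applies.

Assertions (1)--(3) follow from the description of the flat line bundles on $D$.
In (1), every line bundle of degree zero on $D$ is flat.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nine}]
The strict transform $D$ of the cubic is a smooth irreducible anticanonical curve
with $D^2=0$. So it is nef, and Theorem \ref{anti} (1) applies. By Yau's theorem
\cite{Yau78}, the semi-positive curvature form is the Ricci form of a K\"ahler
metric. The last assertion follows from Corollary \ref{curve}.
\end{proof}

Finally, the non-linearizable germs behind Ueda's examples cannot occur as
holonomy in a compact K\"ahler manifold. See \cite{CLPT18} for a study of the
holonomy of compact leaves in projective manifolds.

\begin{cor}\label{hol}
Let $D$ be a smooth connected hypersurface in a compact K\"ahler manifold. Assume
that $D$ is a leaf of a non-singular holomorphic foliation of codimension one
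defined near $D$. If the holonomy group of $D$ is formally linearizable, then it
is holomorphically linearizable.
\end{cor}

\begin{proof}
The group is abelian and isomorphic to its group of multipliers. If it is finite,
we linearize it by averaging. If some multiplier has modulus different from one,
we use Koenigs' theorem and commutativity.

In the remaining case, the multipliers define a flat line bundle $N$ of infinite
order. The formal linearizing coordinate extends along $D$ to a formal first
integral $\widehat w$ with values in $N$ and with divisor $D$. So (C) holds.
Theorem \ref{main} and Lemma \ref{max} (1) give a holomorphic section $W$ of $N$
near $D$ with divisor $D$. Since $H^0(D,N^{-m})=0$ for all $m\ge1$, the formal
function $\widehat w/W$ is constant. Hence $\widehat w$ converges.
\end{proof}

\section{\v Cech cochains and the uniform estimate}\label{S5}

In this section we prove Theorem \ref{key}, and we keep its hypotheses.

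\subsection{Reduction to an estimate for cochains}

Choose finitely many coordinate balls $V_j'\Subset V_j\Subset V_j''\subset U$, and
functions $\rho_j\in C_c^\infty(V_j')$ with $\sum\rho_j=1$ on an open neighborhood
$U_0$ of $|D|$. Put $K:=\bigcup_j{\rm Supp}\,\rho_j$. Every flat line bundle has a
flat unitary frame on each $V''_j$. Below, $C$ denotes various constants that are
independent of $E$ and $\psi$.

Let $E$ and $\psi$ be as in Theorem \ref{key}. Using flat frames, we solve
\[
\dbar p_j=\psi\ \text{ on }V_j,\qquad\sup_{V_j}|p_j|\le C\|\psi\|.
\]
The class of $\psi$ vanishes in $H^1(D,E)$. Hence there are
$\gamma_j\in\Gamma(V_j,\OO_D\otimes E)$ with
\begin{equation}\label{cob}
\gamma_j-\gamma_k=(p_k-p_j)|_D\quad\text{on }V_j\cap V_k .
\end{equation}
Since $V_j$ is Stein, $\gamma_j$ lifts to a holomorphic section $g_j$ of $E$ on
$V_j$. We define the semi-norm
\[
q(\gamma):=\max_j\ \inf_{g_j}\ \sup_{V_j'}|g_j|,
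\]
where $g_j$ runs over all lifts of $\gamma_j$. Given lifts $g_j$, put
\begin{equation}\label{vtheta}
u_j:=p_j+g_j,\qquad v:=\sum_j\rho_ju_j,\qquad\theta:=\frac{\dbar v-\psi}{s}.
\end{equation}
By \eqref{cob}, the quotient $(u_j-u_k)/s$ is holomorphic on $V_j\cap V_k$. On
$U_0\cap V_k$ we have
\begin{equation}\label{theta}
\theta=\sum_j\frac{u_j-u_k}{s}\,\dbar\rho_j ,
\end{equation}
so $\theta$ is smooth. Both $v$ and $\theta$ are supported in $K$.

Division of holomorphic functions by $s$ is continuous for uniform convergence on
compact sets. Therefore, on ${\rm Supp}\,\rho_j\cap{\rm Supp}\,\rho_k$, the quotient
$(u_j-u_k)/s$ is bounded by $C\sup_{V_j'\cap V_k'}|u_j-u_k|$. On $K\setminus U_0$,
the norm $|s|$ is bounded below, and
$\dbar v=\sum_j\rho_j\psi+\sum_j u_j\dbar\rho_j$. Altogether we obtain
\[
\|v\|+\|\theta\|\le C\Big(\|\psi\|+\max_j\sup_{V_j'}|g_j|\Big).
\]
Theorem \ref{key} is thus reduced to the following.

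\begin{prop}\label{cochain}
There is a constant $C$ such that $q(\gamma)\le C\|\psi\|$ for all $E$, $\psi$ and
$\gamma$ as above.
\end{prop}

\subsection{Limits of cochains}

The flat line bundles on $U$ form the compact Lie group
${\rm Hom}(\pi_1(U),U(1))$. We describe a neighborhood of a point of this group.

Let $\mathcal H$ be the space of harmonic $(0,1)$-forms on $X$. Since $X$ is
K\"ahler, these forms are closed, and $a\mapsto a-\overline a$ identifies
$\mathcal H$ with $H^1(X,\sqrt{-1}\R)$. Choose a real vector space $\mathcal B$ of
smooth closed imaginary $1$-forms on $U$ that maps isomorphically onto a
complement of the image of $H^1(X,\sqrt{-1}\R)$ in $H^1(U,\sqrt{-1}\R)$. Fix a norm
$|\bullet|$ on the finite dimensional space $\mathcal B$. Every flat line bundle
close to a given one is obtained by adding to the flat connection a form
\[
a-\overline a+\beta,\qquad a\in\mathcal H,\quad\beta\in\mathcal B,
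\]
with $a$ and $\beta$ small.

Suppose that Proposition \ref{cochain} is false. Then there are $E_\nu$,
$\psi_\nu$ and $\gamma_\nu$ with
\[
q(\gamma_\nu)=1,\qquad\|\psi_\nu\|\to0.
\]
After passing to a subsequence, $E_\nu$ converges to a flat line bundle
$E_\infty$. We regard $E_\nu$ as the smooth hermitian bundle $E_\infty$, with its
connection changed by $a_\nu-\overline{a_\nu}+\beta_\nu$, where $a_\nu\to0$ and
$\beta_\nu\to0$. We can then choose flat unitary frames of $E_\nu$ on the $V_j''$
that converge to those of $E_\infty$. In these frames we regard $\gamma_{\nu,j}$ as
an element of the fixed Fr\'echet space $\Gamma(V_j,\OO_D)$.

\begin{lemm}\label{limit}
The flat line bundle $E_\infty$ is trivial. After passing to a subsequence, we can
choose the lifts so that $v_\nu$ and $\theta_\nu$, defined by \eqref{vtheta},
converge uniformly to smooth limits $v$ and $\theta$. These limits are supported
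in $K$ and satisfy
\[
\dbar v=s\theta,\qquad v\equiv\kappa\mod s\,C^\infty\ \text{ near }D,
\]
for some constant $\kappa\neq0$.
\end{lemm}

\begin{proof}
Choose lifts with $\sup_{V_k'}|g_{\nu,k}|\le2$. By \eqref{cob}, the section
$\gamma_{\nu,j}$ is represented on $V_j\cap V_k'$ by the holomorphic sections
$g_{\nu,k}+p_{\nu,k}-p_{\nu,j}$, which are bounded uniformly in $\nu$. The $V_k'$
cover $|D|$. So by Montel's theorem, after passing to a subsequence,
$\gamma_{\nu,j}$ converges to some $\gamma_j$ in $\Gamma(V_j,\OO_D)$.

The map $\OO(V_j)\to\Gamma(V_j,\OO_D)$ is surjective, hence open. We may therefore
choose new lifts $g_{\nu,j}$ that converge in $\OO(V_j)$ to a lift $g_j$ of
$\gamma_j$. The semi-norm $q$ is continuous, so $q(\gamma)=1$. Since
$p_{\nu,j}\to0$ uniformly, \eqref{cob} shows that the $\gamma_j$ glue to a
non-zero element of $H^0(D,E_\infty)$. By Lemma \ref{fiber} (2), the bundle
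$E_\infty$ is trivial and this element is a constant $\kappa\ne0$.

It follows that $v_\nu$ converges uniformly to $v:=\sum\rho_jg_j$, and that
$v\equiv\kappa$ modulo $s\,C^\infty$ near $D$. By \eqref{vtheta} and \eqref{theta},
the forms $\theta_\nu$ converge uniformly to the smooth form
$\theta:=\dbar v/s$.
\end{proof}

\subsection{Proof of the key estimate}

So far we have worked only near $D$. We now use the compact manifold $X$ to obtain
a contradiction.

\begin{proof}[Proof of Proposition \ref{cochain}]
Since $E_\infty$ is trivial, $E_\nu$ is the trivial bundle with the connection
$d+a_\nu-\overline{a_\nu}+\beta_\nu$. By hypothesis $E_\nu$ does not extend to a
flat line bundle on $X$, so $\beta_\nu\neq0$. After passing to a subsequence,
\[
\beta_\nu/|\beta_\nu|\to\beta\in\mathcal B\setminus\{0\}.
\]
Let $b_\nu$ and $b$ be the $(0,1)$-parts of $\beta_\nu$ and $\beta$. They are
$\dbar$-closed on $U$. For $a\in\mathcal H$, put
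$\dbar_a:=\dbar+a\wedge\bullet$, acting on $L^{-1}$-valued forms on $X$. Note that
$\dbar_a^{\,2}=0$.

By \eqref{vtheta}, the form $\theta_\nu$ is closed for the $\dbar$-operator of
$L^{-1}\otimes E_\nu$. It has compact support in $U$. Extending it by zero, we
obtain the following equation \emph{on $X$}:
\begin{equation}\label{law}
\dbar_{a_\nu}\theta_\nu=-b_\nu\wedge\theta_\nu .
\end{equation}

Since $H^1(X,L^{-1})=0$, every smooth $L^{-1}$-valued $(0,1)$-form $\eta$ on $X$
satisfies
\[
\|\eta\|_{L^2}\le C\big(\|\dbar_a\eta\|_{L^2}+\|\dbar_a^{\,*}\eta\|_{L^2}\big)
\]
for $a=0$. The same inequality holds, with $2C$ in place of $C$, for all small
$a$. By the Hodge decomposition for $\dbar_{a_\nu}$, we can write
\[
\theta_\nu=\eta_\nu+\dbar_{a_\nu}y_\nu,\qquad\dbar_{a_\nu}^{\,*}\eta_\nu=0 .
\]
Then $\dbar_{a_\nu}\eta_\nu=-b_\nu\wedge\theta_\nu$ by \eqref{law}, and therefore
$\|\eta_\nu\|_{L^2}\le C|\beta_\nu|$. A subsequence of $\eta_\nu/|\beta_\nu|$
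converges weakly, and its limit $\eta$ satisfies
\[
\dbar\eta=-b\wedge\theta\quad\text{on }X.
\]
The right hand side is smooth, so we may replace $\eta$ by a smooth solution of
this equation.

Consider the smooth $(0,1)$-form $\zeta:=vb-s\eta$ on $X$, where $vb$ is extended
by zero. We have
\[
\dbar\zeta=s\,\theta\wedge b+s\,b\wedge\theta=0.
\]
Near $D$, write $v=\kappa+sy$ with $y$ smooth. Then
$\zeta-\kappa b=s(yb-\eta)$, and $yb-\eta$ is a $\dbar$-closed $L^{-1}$-valued
form. Hence $\zeta$ and $\kappa b$ define the same class in $H^1(D,\OO_D)$.

Since $\kappa\neq0$, the class of $b$ in $H^1(D,\OO_D)$ comes from $H^1(X,\OO_X)$.
So it is the class of some $a\in\mathcal H$. The closed imaginary form
$\beta-(a-\overline a)$ has $(0,1)$-part $b-a$, and thus maps to zero in
$H^1(D,\OO_D)$. By Lemma \ref{max} (2), its class vanishes in
$H^1(|D|,\sqrt{-1}\R)=H^1(U,\sqrt{-1}\R)$. This contradicts
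$\beta\in\mathcal B\setminus\{0\}$ and the choice of $\mathcal B$.

Proposition \ref{cochain} is proved. This completes the proofs of
Theorem \ref{key} and Theorem \ref{main}.
\end{proof}

\end{document}
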